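\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\eps}{\epsilon}

\title[Families of solutions of decomposable form equations]{A decomposable form equation of degree $d$ in $m$ variables has $O(d^{m-1})$ families of solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth, in the degree, of the number of families of solutions of a decomposable form equation. Let $F$ be a decomposable form of rank $m$ over the $S$-integers of a number field, with irreducible factors of degree at most $d$. We prove that the $S$-integral solutions of $F(x)\in\OO_S^\times$ fall into at most $c(m)^{\#S}d^{m-1}$ families, of which at most $c(m)^{\#S}d^{m-e}$ have dimension $e$. The exponent $m-1$ is optimal. In the bound of Evertse and Gy\H{o}ry the exponent is of order $m^3\#S$.

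It follows that over $\Z$ the equation $F(x)=\pm1$ has $\ll_m(d+\log N)^{m-1}$ solutions of size at most $N$, whatever the coefficients of $F$. For norm forms we also bound the number of families of dimension $e$ by $c(m)^{\#S}d^{\lfloor m/e\rfloor-1}$, which is optimal whenever $e$ divides $m$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Around 1150 Bh\=askara found the least positive solution of $x^2-61y^2=1$, namely $(1766319049,226153980)$. Five centuries later Fermat set the same equation as a challenge. It has infinitely many solutions, but they are easy to describe, because all of them come from powers of one unit of $\Q(\sqrt{61})$. In 1972 Schmidt \cite{S72} showed that every norm form equation behaves in much the same way: its solutions make up finitely many \emph{families}, each parametrized by units of a subfield. In this paper we ask how many families there can be.

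Let $k$ be a number field and $S$ a set of $s$ places containing the archimedean ones. Let $F\in\OO_S[X_1,\dots,X_m]$ be \emph{decomposable of rank $m$}, that is, a nonzero product of linear forms over $\kbar$, some $m$ of which are independent. Suppose that the irreducible factors of $F$ over $k$ have degree at most $d$. For $0\ne a\in\OO_S$ consider
\begin{equation}\label{eq:main}
F(x)\in a\,\OO_S^\times,\qquad x\in\OO_S^m.
\end{equation}
Each irreducible factor of $F$ is a constant times the norm of a linear form. Hence $F(x)=\gamma N_{A/k}(\Phi(x))$, where $\gamma\in k^\times$, the algebra $A$ is a product of extensions of $k$ of degree at most $d$, and $\Phi:k^m\to A$ is linear and injective. We identify $x$ with $\Phi(x)$, and put $V:=\Phi(k^m)$ and $M:=\Phi(\OO_S^m)$.

For a $k$-subalgebra $B\subseteq A$, let $\OO_B$ be the integral closure of $\OO_S$ in $B$. If $\xi$ is a solution and $\xi B\subseteq V$, then every element of $M\cap\xi\OO_B^\times$ is a solution. This set is a \emph{family}, and its \emph{dimension} is $\dim_kB$. Write $\tau(a)$ for the number of ideals of $\OO_S$ dividing $a$.

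\begin{thm}\label{thm:main}
There is a constant $c$, depending only on $m$, such that the solution set of \eqref{eq:main} is a union of families $M\cap\xi_i\OO_{B_i}^\times$ with
$$\sum_i d^{\dim B_i}\le c^s\,\tau(a)^c\,d^m.$$
In particular there are at most $c^s\tau(a)^cd^{m-1}$ of these families, and at most $c^s\tau(a)^cd^{m-e}$ of dimension $e$.
\end{thm}

The large families are thus the rare ones, and this is what is needed to count solutions in a box.

\begin{cor}\label{cor:box}
Suppose that $\OO_S=\Z$. Then, for all $N\ge2$,
$$\#\{x\in\Z^m:F(x)=\pm a,\ \max_j|x_j|\le N\}\ll_m\tau(a)^c\,(d+\log N)^{m-1}.$$
\end{cor}

Both powers are the right ones. The norm form of a totally real field of degree $m$ gives $\gg(\log N)^{m-1}$ solutions, and Section \ref{sec:norm} contains equations over $\Z$ with $\gg_md^{m-1}$ families. We do not compute $c$, and we do not claim that the factor $c^s$ is optimal, although by \cite{EST} it cannot be replaced by a polynomial in $s$.

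\section{Notation, earlier work, and a sketch of the proof}

\subsection{Notation.}
Implied constants depend only on $m$. The absolute values $|\cdot|_v$ of $k$ are normalized so that $|\cdot|_v$ restricts to $|\cdot|_p^{[k_v:\Q_p]/[k:\Q]}$ on $\Q$, and we fix an extension of each to $\kbar$. Put $\eps_v:=[k_v:\R]/[k:\Q]$ for archimedean $v$ and $\eps_v:=0$ otherwise, so that $\sum_v\eps_v=1$. For a vector or a polynomial, $\|\cdot\|_v$ is the largest absolute value of a coefficient.

Let $G:=\mathrm{Gal}(\kbar/k)$, and let $\E_g$ denote the average over $G$. The height of a nonzero vector is $h(z):=\sum_v\E_g\log\|gz\|_v$, and that of a number is $h(\alpha):=h((1,\alpha))$. For $\alpha\ne0$,
\begin{equation}\label{eq:product}
\sum_v\E_g\log|g\alpha|_v=0,\qquad h(\alpha)=\frac12\sum_v\E_g\bigl|\log|g\alpha|_v\bigr|.
\end{equation}
Subalgebras always contain $1$, and a \emph{unit} is an element of $\OO_A^\times$.

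\subsection{Earlier work.}
For an irreducible binary form of degree $d\ge3$ over $\Z$, Bombieri and Schmidt \cite{BS} proved that $|F(x,y)|=a$ has $\ll d^{1+\omega(a)}$ primitive solutions, where $\omega(a)$ is the number of prime factors of $a$. For the Thue--Mahler equation Evertse \cite{E97} obtained a bound of the shape $O(d)^s$. See \cite{T} for recent work on binary forms, including a discussion of bounds deduced from Vojta's inequality, in which the degree is held fixed.

In more variables, the first bound independent of the coefficients was found by Schmidt \cite{S90}, for nondegenerate norm forms. Write $D:=\deg F$. When $a=1$ and there are finitely many solutions modulo $\OO_S^\times$, Evertse \cite{E95} bounded their number by $(2^{33}D^2)^{m^3s}$. For nondegenerate norm forms over $\Z$ he later reduced the exponent of $D$ to about $m^3/3$ \cite{E00}. Families of solutions of general decomposable form equations were counted by Gy\H{o}ry \cite{Gy}. The closest predecessor of Theorem \ref{thm:main} is the following sharpening of that count.

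\begin{thm}[Evertse--Gy\H{o}ry \cite{EG}]
If $a=1$, then the solutions of \eqref{eq:main} form at most $(2D)^{O(m^3s)}$ families, with an absolute implied constant.
\end{thm}

All of these results in several variables rest on the quantitative Subspace Theorem. We use it in the following form.

\begin{thm}[Evertse--Ferretti {\cite[Theorems 2.1 and 2.3]{EF}}]\label{thm:EF}
Let $m\ge2$ and $0<\delta\le1$. Let $\LL$ be a $G$-stable set of at most $R$ linear forms in $m$ variables over $\kbar$, and let $h_\LL$ be the height of the vector of all its $m\times m$ determinants. For each place $v$ of $k$, let $L_{1v},\dots,L_{mv}\in\LL$ be independent. Let $c_{iv}$ be real numbers, zero for $v\notin S$, with $\sum_ic_{iv}=0$ for each $v$ and $\sum_v\max_ic_{iv}\le1$. For $q\ge\max(h_\LL/R,\ \delta^{-1}\log m)$, let $\Pi(q)$ be the set of nonzero $x\in k^m$ with
\begin{equation}\label{eq:twisted}
\sum_v\max_i\bigl(\log|L_{iv}(x)|_v-c_{iv}q\bigr)\le\frac1m\sum_v\log|\det(L_{1v},\dots,L_{mv})|_v-\delta q.
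\end{equation}
Then:
\begin{enumerate}
\item[(a)] The union of the sets $\Pi(q)$ lies in $O_{m,\delta}((\log3R)^2)$ proper subspaces.
\item[(b)] There are $O_{m,\delta}(\log3R)$ intervals $[q_j,\ q_j\delta^{-1}\log3R)$ such that the sets $\Pi(q)$ with $q$ outside these intervals all lie in one proper subspace.
\end{enumerate}
\end{thm}

In \cite{EF} the forms are defined over the ground field. To obtain the statement above, let $K/k$ be a finite Galois extension containing all the coefficients. For a place $w\mid v$ of $K$, write its normalized absolute value as $|g_w(\cdot)|_v^{n_w}$, with $g_w\in G$ and $n_w=[K_w:k_v]/[K:k]$. Then apply \cite{EF} over $K$ to the forms $g_w^{-1}L_{iv}$ and the weights $n_wc_{iv}$.

We also need the two standard lemmas behind Roth's theorem. The \emph{index} of $P$ at a point, with respect to $(r_1,\dots,r_n)$, is the least value of $\sum\nu_i/r_i$ for which the derivative of $P$ of order $\nu$ is nonzero there.

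\begin{lem}[{\cite[Lemmas 6.3.4 and 6.3.7]{BG}}]\label{lem:BG}
\
\begin{enumerate}
\item[(a)] Let $[k(\alpha):k]\le d$ and let $t>0$ satisfy $dt^n/n!\le1/2$. For all sufficiently large $r_1\ge\dots\ge r_n$, there is a nonzero $P\in k[X_1,\dots,X_n]$ with partial degrees at most $r_i$, index at least $t$ at $(\alpha,\dots,\alpha)$, and $h(P)\ll_nr_1(h(\alpha)+1)$.
\item[(b)] Let $P\ne0$ have partial degrees at most $r_i$, and let $0<\omega\le1/2$. If $r_{i+1}\le\omega r_i$ and $r_ih(\beta_i)\ge\omega^{-1}(h(P)+4nr_1)$ for all $i$, then $P$ has index at most $2n\omega^{1/2^{n-1}}$ at $(\beta_1,\dots,\beta_n)$.
\end{enumerate}
\end{lem}

\subsection{Sketch of the proof.}
After dividing by one solution and enlarging $S$, we have to describe the units in $V$. As in \cite{S72,EG}, we argue by induction on the dimension. If the stabilizer $\{z\in A:zV\subseteq V\}$ is larger than $k$, we take it as the new ring of scalars. This is why number fields are needed even for equations over $\Z$. Otherwise we use the following proposition, in which lowering the dimension by one costs only one factor of $d$.

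\begin{prop}\label{prop:cover}
Let $V\subseteq A$ be a subspace of dimension $m\ge2$ with stabilizer $k$. Then the units in $V$ lie in a collection of proper subspaces $W$ with $\sum_Wd^{\dim W}\le O(1)^sd^m$.
\end{prop}

To apply the Subspace Theorem one picks, at each place in $S$, a basis among the linear factors of $F$. There are roughly $d^{ms}$ ways to do so, which is far too many. We instead draw just two bases at random, from a Galois-invariant distribution, and at each place keep the better of the two. As in the treatment of unit equations (see \cite{ESS}), the two bases differ in one element. By the product formula a single random basis breaks even on average, and the freedom to choose between two gains a fixed proportion of the height.

Call a point \emph{diffuse} if it is not extremely close to any of the hyperplanes of $F$. For such a point the gain has no long tail, so it is achieved with good probability, and few subspaces contain all the diffuse points. A \emph{concentrated} point is very close to one of $O(d)$ hyperplanes, and for each of these Theorem \ref{thm:EF} supplies about $(\log d)^2$ subspaces. The logarithms do no harm in codimension two or more. Subspaces of codimension one yield very good approximations to an algebraic number, and we count those with a gap principle and the Thue--Siegel--Roth method, in the spirit of \cite{BS}.

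\section{The partition}

Until the end of Section \ref{sec:diffuse}, $V$ is as in Proposition \ref{prop:cover}, and its set of units $\UU$ is nonempty. Since $d$ is only an upper bound for the degrees, and increasing it by a bounded factor affects only the constants, we assume that $d$ is large in terms of $m$.

\subsection{A random pair of bases.}
Let $\Omega$ be the set of $k$-algebra homomorphisms $A\to\kbar$. Its $G$-orbits have size at most $d$. We view its elements as linear forms on $V\otimes\kbar$. They span the dual space, and none is zero. A \emph{circuit} is a minimal dependent subset of $\Omega$. A subset is \emph{connected} if it cannot be split into two nonempty parts whose spans meet only in $0$. Every subset is partitioned into connected components, whose spans form a direct sum, and two distinct elements are in the same component exactly when some circuit of the subset contains both \cite[Chapter 4]{Ox}.

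\begin{lem}
Some union $\Sigma\subseteq\Omega$ of at most $2m$ orbits is connected and spans the dual space.
\end{lem}

\begin{proof}
First, $\Omega$ is connected. A splitting $\Omega=\Omega_1\sqcup\Omega_2$ would make $V\otimes\kbar\subseteq\kbar^\Omega$ the product of its two projections. The indicator function of $\Omega_1$ would then stabilize it. But stabilizers commute with extension of scalars, so only constants do.

Begin with at most $m$ orbits that span. Their union has at most $m$ components. If it has more than one, then, as $\Omega$ is connected, some $\sigma\in\Omega$ lies in the span of no single component. Adjoin the orbit of $\sigma$. Every new element lies in a circuit with old elements, and $\sigma$ lies in a circuit meeting two old components. So the number of components drops, and we repeat.
\end{proof}

For each unordered pair $\sigma,\sigma'\in\Sigma$, possibly equal, fix a set $H\subseteq\Sigma$ of size $m-1$ such that $H\cup\{\sigma\}$ and $H\cup\{\sigma'\}$ are bases. For $\sigma\ne\sigma'$, one finds $H$ by taking a circuit through both, deleting $\sigma'$, extending to a basis, and deleting $\sigma$.

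Let $\pi$ be the average of the uniform probability measures on the orbits in $\Sigma$. Draw $\sigma,\sigma'$ independently from $\pi$, put $I:=H\cup\{\sigma\}$ and $J:=H\cup\{\sigma'\}$, and then translate $(\sigma,\sigma',I,J)$ by a Haar-random element of $G$. We write $\E$ for the resulting expectation. The law of $(\sigma,\sigma')$ is still $\pi\times\pi$, and $I$ and $J$ have the same $G$-invariant law.

\subsection{The choice of origin.}
For a basis $I\subseteq\Sigma$, let $\det I$ be its determinant with respect to some $k$-basis of $V$. For $u\in\UU$ define
\begin{align*}
Z_v(u,I)&:=\log|\det I|_v-\sum_{\rho\in I}\log|\rho u|_v,\\
\eta(u)&:=\sum_{v\in S}\E\,\bigl|Z_v(u,I)-Z_v(u,J)\bigr|.
\end{align*}
The number $\eta(u)$ does not depend on the $k$-basis. It is also unchanged if $V$ and $u$ are divided by the same unit. We may therefore assume that $1\in\UU$ and that $\eta(1)\le\eta(u)+1$ for all $u\in\UU$. Having done so, we define the \emph{size} of $u$ to be
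$$\ell(u):=1+\max_{\rho,\rho'\in\Sigma}h(\rho u/\rho'u).$$

\begin{lem}\label{lem:origin}
For all $u\in\UU$ we have $\ell(u)\le4m\,\eta(u)+2m+1$.
\end{lem}

\begin{proof}
The difference between $Z_v(u,I)-Z_v(u,J)$ and $Z_v(1,I)-Z_v(1,J)$ is $\log|\sigma'u|_v-\log|\sigma u|_v$. Put $\mu_v:=\E\log|\sigma'u|_v$. Since $\sigma$ and $\sigma'$ are independent,
$$\sum_{v\in S}\E\,\bigl|\log|\sigma u|_v-\mu_v\bigr|\le\sum_{v\in S}\E\,\bigl|\log|\sigma u|_v-\log|\sigma'u|_v\bigr|\le2\eta(u)+1.$$
The uniform measure on any orbit is at most $2m\pi$. Now apply the second formula of \eqref{eq:product} to the $S$-unit $\rho u/\rho'u$, and use the triangle inequality through $\mu_v$.
\end{proof}

\subsection{The choice of coordinates.}
A \emph{frame} is a set of $m+1$ elements of $V$, any $m$ of which are independent. A set containing no frame lies in $m$ proper subspaces: either it fails to span, or it lies in the coordinate hyperplanes of any basis that it contains. So we may assume that $\UU$ contains a frame. Let $T$ be the least positive integer for which there is a frame $y_0,\dots,y_m\in\UU$ with all $\ell(y_j)\le T$.

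Write $y_0=e_1+\dots+e_m$ with $e_j\in k^\times y_j$. From now on $x=(x_1,\dots,x_m)$ denotes the coordinate vector of $u$ in the basis $e_1,\dots,e_m$, and determinants are taken in this basis. For $\sigma\in\Sigma$ let
$$L_\sigma:=\sum_j\frac{\sigma e_j}{\sigma y_0}X_j.$$
Its coefficients are nonzero and lie in an extension of $k$ of degree at most $d$. For $u\in\UU$, the value $L_\sigma(x)=\sigma(u/y_0)$ is an $S$-unit.

\begin{lem}\label{lem:coords}
The coefficients of each $L_\sigma$ have height $\ll T$, and $h(x)\ll\ell(u)+T$ for $u\in\UU$.
\end{lem}

\begin{proof}
Fix $\sigma$ and a basis $I$. For $w\in\UU$, the vector $w^*:=(\rho w/\sigma w)_{\rho\in I}$ has entries of height at most $\ell(w)$. If $w=\sum_{j=1}^mz_jy_j$, then $w^*=\sum_j(z_j\sigma y_j/\sigma w)\,y_j^*$. By Cramer's rule, $z_j\sigma y_j/\sigma w$ has height $\ll\ell(w)+T$. For $w=y_0$ these numbers are the coefficients of $L_\sigma$. Dividing the numbers for $w=u$ by those for $w=y_0$ gives $x_j\sigma y_0/\sigma u$, a vector proportional to $x$.
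\end{proof}

Let $L_I$ be the matrix of the forms $L_\sigma$ with $\sigma\in I$, and put
\begin{align*}
\lambda_v(\sigma,u)&:=\log\frac{m^{\eps_v}\|L_\sigma\|_v\|x\|_v}{|L_\sigma(x)|_v}\ge0,\qquad\lambda(\sigma,u):=\sum_{v\in S}\lambda_v(\sigma,u),\\
\Delta_v(I)&:=\sum_{\sigma\in I}\log\bigl(m^{\eps_v}\|L_\sigma\|_v\bigr)-\log|\det L_I|_v\ge0.
\end{align*}
Rescaling the forms in a basis does not change $Z_v$, so
\begin{equation}\label{eq:Z}
Z_v(u,I)=\log|\det L_I|_v-\sum_{\sigma\in I}\log|L_\sigma(x)|_v=\sum_{\sigma\in I}\lambda_v(\sigma,u)-\Delta_v(I)-m\log\|x\|_v.
\end{equation}

\subsection{Small, concentrated, and diffuse points.}
Let $C_0$ be a large constant depending only on $m$. It is chosen after the constants $Q_0$, $C_1$ and the two values of $\delta$ that appear below, none of which depends on it. We call $u\in\UU$
\begin{itemize}
\item \emph{small} if $\ell(u)\le\max(T-1,C_0)$;
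\item \emph{concentrated} if it is not small and $\lambda(\sigma,u)\ge2md^{1/m}\ell(u)$ for some $\sigma\in\Sigma$;
\item \emph{diffuse} otherwise.
\end{itemize}
Whenever $\ell(u)>T-1$, and in particular whenever $u$ is not small,
\begin{equation}\label{eq:hx}
T\le2\ell(u),\qquad h(x)\ll\ell(u).
\end{equation}

We shall apply Theorem \ref{thm:EF} with $R:=d^2$ and with $\LL$ consisting of the $X_j$, the $L_\sigma$, and the quotients of each $L_\sigma$ by each of its coefficients. Then $\#\LL\ll d$, and $h_\LL\ll dT$ by Lemma \ref{lem:coords}. Hence, if $u$ is not small, any $q\ge\ell(u)$ is in the range allowed by the theorem.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Small points.}
We use a familiar box argument; compare \cite[\S4]{E10}.

\begin{lem}\label{lem:small}
The small points lie in $O(1)^s$ proper subspaces.
\end{lem}

\begin{proof}
The points with $\ell(u)\le T-1$ contain no frame, so they lie in $m$ proper subspaces. The others have $h(x)\ll1$. Divide the sup-norm unit sphere of $\CC^m$ into $O_\eps(1)$ pieces of diameter at most $\eps$, and sort the points by the piece containing their direction at each archimedean place. This gives $O_\eps(1)^s$ classes. If $x^{(1)},\dots,x^{(m)}$ are independent and in one class, then
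$$-\sum_rh(x^{(r)})=\sum_v\log\frac{|\det(x^{(1)},\dots,x^{(m)})|_v}{\prod_r\|x^{(r)}\|_v}\le\log\eps+O(1).$$
This is impossible for a sufficiently small constant $\eps$.
\end{proof}

\subsection{Concentrated points.}
We begin with approximation in one variable. As the exponent is a power of the degree, boundedly many variables suffice in Roth's method, and the count does not grow with $d$.

\begin{lem}\label{lem:roth}
Let $C\ll1$ and $[k(\alpha):k]\le d$. Let $b_v\ge0$ $(v\in S)$ have sum $1$, let $S'$ be the set where $b_v>0$, and suppose that $|\alpha|_v\le1$ on $S'$. Then there are only $O(1)$ elements $\beta\in k$ for which one can find $\ell\ge1$ and $\theta_v\ge0$ with
$$h(\alpha)+h(\beta)+\sum_{v\in S'}\theta_v\le C\ell,\qquad\log|\alpha-\beta|_v\le\theta_v-b_vd^{1/m}\ell\quad(v\in S').$$
\end{lem}

\begin{proof}
Discard $\beta=\alpha$, and fix $\ell$ and $(\theta_v)$ for each remaining $\beta$. If $\beta\ne\beta'$ and $\ell\le\ell'$, then
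$$-h(\beta-\beta')\le\sum_{v\in S'}\log|\beta-\beta'|_v\le O(\ell')-d^{1/m}\ell.$$
This gives the gap principle $\ell'\ge d^{1/(2m)}\ell$. Also $\alpha-\beta$ has at most $d$ conjugates over $k$, so $\sum_{v\in S'}\log|\alpha-\beta|_v\ge-d\,h(\alpha-\beta)$. Therefore
\begin{equation}\label{eq:liouville}
h(\beta)\ge\ell/d-h(\alpha)-1.
\end{equation}

Let $n:=2m$ and $t:=d^{-1/n}$, and define $\omega$ by $2n\omega^{1/2^{n-1}}=t/2$. Then $\omega^{-1}\le d^{O(1)}$. Suppose that the number of $\beta$ exceeds a suitable constant. By the gap principle we can select $\beta_1,\dots,\beta_n$ whose parameters satisfy
$$\ell_1\ge d^2\omega^{-1}(h(\alpha)+1),\qquad\ell_{i+1}\ge2\omega^{-1}\ell_i.$$
Let $Y$ be very large, put $r_i:=\lfloor Y/\ell_i\rfloor$, and take $P$ from Lemma \ref{lem:BG}(a). By \eqref{eq:liouville}, $r_ih(\beta_i)\ge Y/(4d)$, whereas $\omega^{-1}(h(P)+4nr_1)\ll Y/d^2$. So Lemma \ref{lem:BG}(b) applies. It gives a divided derivative $P_1$ of $P$ that is nonzero at $\boldsymbol\beta:=(\beta_1,\dots,\beta_n)$ and has index at least $t/2$ at $(\alpha,\dots,\alpha)$.

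For $v\notin S'$ we use the trivial estimate
$$\log|P_1(\boldsymbol\beta)|_v\le\log\|P\|_v+O(\eps_vY)+\sum_ir_i\log\max(1,|\beta_i|_v).$$
For $v\in S'$ we expand $P_1$ about $(\alpha,\dots,\alpha)$. Every exponent $\nu$ that occurs has $\nu_i\le r_i$ and $\sum\nu_i\ell_i\ge tY/4$. Since $|\alpha|_v\le1$,
$$\log|P_1(\boldsymbol\beta)|_v\le\log\|P\|_v+O(\eps_vY)+\sum_ir_i\theta_{iv}-b_vd^{1/m}tY/4.$$
Summing over all places yields $0\le O(Y)-d^{1/(2m)}Y/4$, which is false for large $d$.
\end{proof}

\begin{lem}\label{lem:spike}
There is a constant $Q_0\ge1$, depending only on $m$, with the following property. Let $\sigma\in\Sigma$ and $Q\ge Q_0$. Then the points $u$ that are not small and satisfy $\lambda(\sigma,u)\ge2mQ\ell(u)$ lie in $O(1)^s(\log d)^2$ proper subspaces. If $Q=d^{1/m}$, these may be chosen so that only $O(1)^s$ are hyperplanes.
\end{lem}

\begin{proof}
\emph{Reduction to one system of inequalities.} This step is Mahler's device. Split $S$ into $m$ parts according to which coefficient of $L_\sigma$ is largest. Given $u$, the sum $\Lambda$ of the $\lambda_v(\sigma,u)$ over one of these parts is at least $2Q\ell(u)$. Put $n_v:=\lfloor2s\lambda_v(\sigma,u)/\Lambda\rfloor$ on that part and $n_v:=0$ at all other places. Then $s\le\sum n_v\le2s$, so there are at most $m8^s$ possibilities for the part and the vector $(n_v)$. Fix one, and put $b_v:=n_v/\sum_wn_w$ and $S':=\{v:b_v>0\}$.

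Renumber the coordinates so that the relevant coefficient is the first, and divide by it to obtain $L=X_1+\sum_{j\ge2}\alpha_jX_j$. For $v\in S'$ we have $\|L\|_v=1$, and every point of our class satisfies
\begin{equation}\label{eq:system}
\log|L(x)|_v\le\log\bigl(m^{\eps_v}\|x\|_v\bigr)-b_vQ\ell(u).
\end{equation}

\emph{The possible sizes.} Apply Theorem \ref{thm:EF} with the forms $L,X_2,\dots,X_m$ on $S'$ and the coordinate forms elsewhere. Take $c_{1v}:=-(m-1)b_v/m$ and $c_{iv}:=b_v/m$ for $i\ge2$. All determinants are $1$. For $q:=Q_0\ell(u)$, the left side of \eqref{eq:twisted} is at most $h(x)+\log m-q/m$. By \eqref{eq:hx} this is at most $-q/(2m)$ once $Q_0$ is large. By part (b), with $\delta=1/(2m)$, the points of the class outside one proper subspace have sizes in $O((\log d)^2)$ intervals $[2^i,2^{i+1})$.

\emph{One subspace for each interval.} Let $W_i$ be the span of the points of the class with size in $[2^i,2^{i+1})$, and put $\ell:=2^i$. A determinant is unchanged if the coordinate $X_1$ is replaced by $L$. So for any $m$ of these points and every place $v$, \eqref{eq:system} gives
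\begin{equation}\label{eq:det}
\log|\det(x^{(1)},\dots,x^{(m)})|_v\le\sum_r\log\|x^{(r)}\|_v+\eps_v\log(m\cdot m!)-b_vQ\ell.
\end{equation}
The right sides sum to at most $O(\ell)-Q\ell<0$. Hence the determinant vanishes, and $W_i\ne V$. This proves the first assertion.

\emph{Few hyperplanes.} Let $Q=d^{1/m}$, and suppose that $W_i$ is a hyperplane, spanned by points $x^{(1)},\dots,x^{(m-1)}$ as above. Its equation is $\sum_j\phi_jz_j:=\det(x^{(1)},\dots,x^{(m-1)},z)=0$. Put
$$\psi_v:=\sum_{r<m}\log\|x^{(r)}\|_v+\eps_v\log(m\cdot m!).$$
Then $\log\|\phi\|_v\le\psi_v$ for all $v$, and $\sum_v\psi_v\ll\ell$. For $j\ge2$, the vector $e_j-\alpha_je_1$ is killed by $L$ and has norm $1$ on $S'$. Using it as the last vector in \eqref{eq:det} gives
$$\log|\phi_j-\alpha_j\phi_1|_v\le\psi_v-b_vQ\ell\qquad(v\in S').$$
If $\phi_1=0$, this makes $h(\phi)$ negative. So $\phi_1\ne0$. Now $\beta:=\phi_j/\phi_1$ satisfies the conditions of Lemma \ref{lem:roth} for $\alpha:=\alpha_j$, with $\theta_v:=\psi_v-\log|\phi_1|_v$. Indeed these $\theta_v$ are nonnegative at every place and have sum $\ll\ell$, while $h(\beta)\ll\ell$ and $h(\alpha_j)\ll T\ll\ell$. Thus each $\phi_j/\phi_1$ takes $O(1)$ values as $i$ varies, and only $O(1)$ distinct hyperplanes occur among the $W_i$.
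\end{proof}

Since $\#\Sigma\le2md$, we obtain:

\begin{cor}\label{cor:conc}
The concentrated points lie in the union of $O(1)^sd$ hyperplanes and $O(1)^sd(\log d)^2$ subspaces of codimension at least two.
\end{cor}

\subsection{Diffuse points.}\label{sec:diffuse}
Put $\kappa:=\sum_{v\in S}\E\log|\det L_I|_v$. The \emph{gain} of $u$ for the pair $(I,J)$ is
$$\Gamma(u;I,J):=\sum_{v\in S}\max\bigl(Z_v(u,I),Z_v(u,J)\bigr)-\kappa.$$
We say that $(I,J)$ \emph{catches} $u$ if $\Gamma(u;I,J)\ge\ell(u)/(20m)$.

\begin{lem}\label{lem:prob}
Each diffuse point is caught with probability $\gg d^{-1/m}$.
\end{lem}

\begin{proof}
The numbers $L_\sigma(x)$ are $S$-units and the law of $I$ is $G$-invariant. So \eqref{eq:product} and \eqref{eq:Z} give
\begin{equation}\label{eq:mean}
\sum_{v\in S}\E Z_v(u,I)=\sum_{v\in S}\E Z_v(u,J)=\kappa.
\end{equation}
The maximum of two numbers exceeds their mean by half their distance. Hence $\E\Gamma=\eta(u)/2$. By Lemma \ref{lem:origin} and the choice of $C_0$, this is at least $\ell(u)/(10m)$.

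Next we bound $\Gamma$ from above. Substituting \eqref{eq:Z} into \eqref{eq:mean} shows that
$$-m\sum_{v\in S}\log\|x\|_v-\kappa\le\sum_v\E\Delta_v(I)=\E\sum_{\sigma\in I}\bigl(h(L_\sigma)+\log m\bigr)\ll T.$$
Using \eqref{eq:Z} once more, and then the fact that $u$ is diffuse, we find
$$\Gamma(u;I,J)\le\sum_{\sigma\in I\cup J}\lambda(\sigma,u)+O(T)\le O\bigl(d^{1/m}\ell(u)\bigr).$$
If $p$ is the probability in question, it follows that $1/(10m)\le1/(20m)+O(pd^{1/m})$.
\end{proof}

\begin{lem}\label{lem:caught}
The diffuse points caught by a given pair $(I,J)$ lie in $O(1)^s(\log d)^2$ proper subspaces.
\end{lem}

\begin{proof}
By Lemma \ref{lem:spike} with $Q=Q_0$, we may discard the points for which $\lambda(\sigma,u)\ge2mQ_0\ell(u)$ for some $\sigma\in I\cup J$. At the cost of a factor $2^s$, we may also fix for each $v\in S$ the basis $I_v\in\{I,J\}$ that attains the maximum in $\Gamma$.

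Write $I_v=\{\sigma_{1v},\dots,\sigma_{mv}\}$. The vector $(\lambda_v(\sigma_{iv},u)/\ell(u))_{i,v}\in\R^{ms}$ has nonnegative entries with sum at most $C_1:=4m^2Q_0$. Put $\eps:=1/(80m^2)$. By the volume bound for packings of $\ell^1$-balls, a maximal $\eps$-separated set of such vectors has $O(1)^s$ elements. So it is enough to treat the points whose vector is within $\ell^1$-distance $\eps$ of a fixed one, say $(b_{iv})$.

For $v\in S$, let $L_{iv}$ be $L_{\sigma_{iv}}$ divided by a coefficient of largest absolute value at $v$, and put
$$c_{iv}:=\frac1{C_1}\Bigl(\frac1m\sum_jb_{jv}-b_{iv}\Bigr),\qquad q:=C_1\ell(u).$$
Then $\sum_ic_{iv}=0$ and $\sum_v\max_ic_{iv}\le1$. The sum $\log|L_{iv}(x)|_v+\lambda_v(\sigma_{iv},u)$ is independent of $i$. Consequently
\begin{align*}
\sum_{v\in S}\max_i\bigl(\log|L_{iv}(x)|_v-c_{iv}q\bigr)&\le\frac1m\sum_{v\in S}\sum_i\log|L_{iv}(x)|_v+2\eps\ell(u)\\
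&=\frac1m\Bigl(\sum_{v\in S}\log|\det(L_{1v},\dots,L_{mv})|_v-\kappa-\Gamma\Bigr)+2\eps\ell(u).
\end{align*}

For $v\notin S$, let the $L_{iv}$ be the forms $L_\sigma$ of a basis whose determinant is largest at $v$. These places contribute zero to the left side of \eqref{eq:twisted}. By \eqref{eq:product},
$$\sum_{v\notin S}\log|\det(L_{1v},\dots,L_{mv})|_v\ge\sum_{v\notin S}\E\log|\det L_I|_v=-\kappa.$$
Since $\Gamma/m-2\eps\ell(u)\ge\ell(u)/(40m^2)$, inequality \eqref{eq:twisted} holds with $\delta:=1/(40m^2C_1)$. Theorem \ref{thm:EF}(a) finishes the proof.
\end{proof}

\begin{cor}\label{cor:diffuse}
The diffuse points lie in $O(1)^sd$ proper subspaces.
\end{cor}

\begin{proof}
Take $n$ diffuse points in general position, meaning that every subset of size at most $m$ is independent. By Lemma \ref{lem:prob}, some pair catches $\gg nd^{-1/m}$ of them. A proper subspace contains at most $m-1$ of them. So Lemma \ref{lem:caught} gives $n\le O(1)^sd^{1/m}(\log d)^2$.

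Now choose such a set that is maximal. Every diffuse point is in the span of at most $m-1$ of its elements. The number of these spans is at most $(n+1)^{m-1}\le O(1)^sd^{1-1/m}(\log d)^{2m-2}\le O(1)^sd$.
\end{proof}

\subsection{End of the proof.}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Take all the subspaces given by Lemma \ref{lem:small} and Corollaries \ref{cor:conc} and \ref{cor:diffuse}. For these,
$$\sum_Wd^{\dim W}\le O(1)^s\bigl(d\cdot d^{m-1}+d(\log d)^2\cdot d^{m-2}\bigr)\le O(1)^sd^m.\qedhere$$
\end{proof}

We now remove the hypothesis on the stabilizer.

\begin{thm}\label{thm:units}
Let $A$ be a finite product of extensions of $k$ of degree at most $d$, and let $V\subseteq A$ be any subspace of dimension $m$. Then $V\cap\OO_A^\times$ is a union of cosets $u_i\OO_{B_i}^\times$, where the $B_i$ are subalgebras with $u_iB_i\subseteq V$ and $\sum_id^{\dim B_i}\le O(1)^sd^m$.
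\end{thm}

\begin{proof}
We induct on $m$, for all $k$ and $S$ at once. We may assume that $V$ contains a unit, and then that $1\in V$. If $m=1$, the single coset $\OO_S^\times$ suffices. Let $m\ge2$, and let $E\subseteq V$ be the stabilizer of $V$. If $E=k$, apply the inductive hypothesis to each subspace from Proposition \ref{prop:cover}.

If $E\ne k$, write $E=\prod_jE_j$ as a product of fields. Its idempotents give decompositions $A=\prod A_j$ and $V=\prod V_j$, and the set of units in $V$ is the product of the sets of units in the $V_j$. Each $V_j$ is an $E_j$-subspace of $A_j$ of dimension $m_j<m$. The fields $E_j$ have at most $ms$ places above $S$ in total. Apply the inductive hypothesis to $V_j$ over $E_j$, obtaining cosets with algebras $B_{ji}$. A product of such cosets, one for each $j$, is a coset of the required kind for the product algebra $B$. Finally,
$$\sum d^{\dim_kB-m}=\prod_j\sum_id^{[E_j:k](\dim_{E_j}B_{ji}-m_j)}\le\prod_j\sum_id^{\dim_{E_j}B_{ji}-m_j}\le O(1)^s.\qedhere$$
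\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathfrak m$ be the fractional ideal of $\OO_A$ generated by $M$. By Gauss's lemma, $\gamma N_{A/k}(\mathfrak m)$ is the content of $F$, so it is integral. Hence, for every solution $\xi$, the ideal $\xi\mathfrak m^{-1}$ is integral and has norm dividing $a$.

Let $\tilde S$ consist of $S$ and the primes of $\OO_S$ dividing $a$, so that $\#\tilde S\le s+\log_2\tau(a)$. Fix a solution $\xi_0$. Every solution is $\xi_0$ times an $\tilde S$-unit in $\xi_0^{-1}V$. Theorem \ref{thm:units}, applied with $\tilde S$, puts the solutions into cosets of the $\tilde S$-unit groups of subalgebras $B_i$, with $\sum d^{\dim B_i}\le O(1)^s\tau(a)^{O(1)}d^m$.

Consider one of these cosets, with algebra $B$. Each prime $\mathfrak p\mid a$ has at most $m$ primes of $\OO_B$ above it. Choose a prime of $\OO_A$ above each of those. The valuation of $\xi\mathfrak m^{-1}$ at a chosen prime lies between $0$ and $\mathrm{ord}_{\mathfrak p}(a)$. If two solutions in the coset have the same valuations at all the chosen primes, their quotient is in $\OO_B^\times$. So the solutions in the coset form at most $\tau(a)^m$ families with algebra $B$.
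\end{proof}

\section{Counting solutions in a box}

\begin{proof}[Proof of Corollary \ref{cor:box}]
Let $\xi\in A^\times$ and $\xi B\subseteq V$, with $\dim B=e$. We claim that $\xi\OO_B^\times$ contains $\ll(\log N)^{e-1}$ integer points of size at most $N$. Granting this, Theorem \ref{thm:main} bounds the number of solutions by $O(\tau(a)^c\sum_{e=1}^md^{m-e}(\log N)^{e-1})$, as required.

We prove the claim by induction on $e$, the case $e=1$ being clear. Let $W:=\Phi^{-1}(\xi B)\subseteq\Q^m$. Each of the $e$ homomorphisms $\rho:B\to\CC$ gives a nonzero linear form $f_\rho(x):=\rho(\Phi(x)/\xi)$ on $W\otimes\R$. Let $\|f_\rho\|$ be its Euclidean operator norm. Any $e$ independent integer vectors span a parallelepiped of volume at least $1$. So, for a small constant $\eps$, the integer points of $W$ of size at most $N$ with $|f_\rho(x)|\le\eps N^{-m}\|f_\rho\|$ lie in a proper subspace of $W$. Apply Theorem \ref{thm:units} to the corresponding subspaces of $B$, with $m$ in place of $d$. The points of $\xi\OO_B^\times$ in these $e$ subspaces then fall into $O(1)$ cosets of smaller dimension, to which the inductive hypothesis applies.

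For the other points, the vectors $(\log|f_\rho(x)|)_\rho$ lie in a fixed cube of side $O(\log N)$ and have coordinate sum zero. They are covered by $O((\log N)^{e-1})$ unit cubes. Each cube accounts for $O(1)$ points, because there are only boundedly many algebraic integers of bounded degree with bounded conjugates.
\end{proof}

\section{Optimizing the count for norm forms}\label{sec:norm}

When $F$ is irreducible, families of large dimension are rarer still.

\begin{prop}\label{prop:norm}
If $A$ is a field, then the solutions of \eqref{eq:main} form a union of families of which, for each $e$, at most $O(1)^s\tau(a)^{O(1)}d^{\lfloor m/e\rfloor-1}$ have dimension $e$.
\end{prop}

\begin{proof}
By the proof of Theorem \ref{thm:main}, it suffices to prove the corresponding statement for the units in $V$. For a subfield $B$ of degree $e$ over $k$, put $V^B:=\{z\in A:zB\subseteq V\}$. This is a $B$-vector space of dimension at most $\lfloor m/e\rfloor$.

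We first show that $V^B\ne0$ for only $O(1)$ subfields. Fix $e\le m$, and consider the tuples $(w_1,\dots,w_e)$ in $V\otimes\kbar\subseteq\kbar^\Omega$ whose products $w_iw_j$ span a space of dimension at most $e$. They are defined by equations of bounded degree in boundedly many variables, so by B\'ezout's inequality they form a variety with $O(1)$ irreducible components. Restrict to the open subset where the $w_i$ are independent and no element of $\Omega$ kills them all.

There the span $W$ of the $w_i$ contains an invertible element $z$, and $z^{-1}W$ is a subalgebra of dimension $e$. It corresponds to the partition of $\Omega$ into $e$ blocks given by proportionality on $W$. For a fixed partition into $e$ blocks, proportionality within each block is a closed condition, and it forces the partition attached to $W$ to be that one. The partition is therefore constant on each component. A nonzero element of $V^B$ gives a tuple whose subalgebra is $B\otimes\kbar$, so there are $O(1)$ such $B$.

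For each of them, apply Theorem \ref{thm:units} to $V^B$ over the ground field $B$. This gives $O(1)^sd^{\lfloor m/e\rfloor-1}$ cosets, of which we keep those whose algebra is exactly $B$. Given a unit $u\in V$, choose $B$ maximal with $u\in V^B$. A coset containing $u$ in the covering of $V^B$ has an algebra $B'\supseteq B$ with $uB'\subseteq V$. So $B'=B$, and that coset was kept.
\end{proof}

Finally we check that the exponent is attained whenever $m=er$. The case $e=1$ shows that the exponent $m-1$ in Theorem \ref{thm:main} is optimal. Let $B$ be a totally real field of degree $e$, and let $p>m$ be prime. Let $\theta$ be a root of $\prod_{i=1}^p(X-i)-1$, which is irreducible over $\Q$ by a classical result of Schur. Then $A:=B(\theta)$ has degree $d=ep$. Take $a=1$, and let $F$ be the norm form of the module $M:=\sum_{j<r}\OO_B\theta^j$.

Each $\theta-i$ is a unit. The products $\xi$ of $r-1$ distinct such units give $\binom p{r-1}$ families $\xi\OO_B^\times$, lying on distinct $B$-lines. In any covering of the solutions by finitely many families, one family contains a coset of a finite-index subgroup of $\OO_B^\times$ inside $\xi\OO_B^\times$. Since $B$ is totally real, that subgroup generates $B$, so the algebra $B'$ of this family contains $B$. As $[A:B]$ is prime and $\dim B'\le m<d$, we have $B'=B$. Thus the covering uses at least $\binom p{r-1}\gg d^{m/e-1}$ families of dimension $e$.

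\end{document}
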